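\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=1in,vmargin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\p}{{\partial}}
\newcommand{\dbar}{{\bar{\partial}}}
\newcommand{\su}{{\mathfrak{su}}}
\newcommand{\LA}{\langle}
\newcommand{\RA}{\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\CS}{CS}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[A short proof of the \L ojasiewicz inequality on $S^2$]
{A short proof of the \L ojasiewicz inequality for maps of the 2-sphere}
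\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof that every $u \in W^{2,2}(S^2,S^2)$ of energy at most $4\pi k$ satisfies
\[
\dist\left( E(u), 4\pi\Z \right) \leq C_k \| \T(u) \|_{L^2}^{1 + \frac{1}{4k}}.
\]
This contains Waldron's \L ojasiewicz inequality, and removes the nonconstancy hypothesis under which he obtained an exponent greater than one. No bubble-tree analysis is needed. Instead, we express the energy as the Chern-Simons action of a loop of almost-flat connections, and apply potential theory to the logarithms of the holomorphic and antiholomorphic energy densities.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Background and main result}
Let $S^2 \subset \R^3$ be the unit sphere. The Dirichlet energy and the tension field of a map $u : S^2 \to S^2$ are
\[
E(u) = \frac12 \int_{S^2} |du|^2 \, dV, \qquad \T(u) = \Delta u + |du|^2 u.
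\]
When $\T(u) = 0,$ the map is holomorphic or antiholomorphic \cite[(11.5)]{eellslemaire}, so that $E(u) \in 4\pi\Z.$ A \emph{\L ojasiewicz inequality} is a stable form of this fact:
\begin{equation}\label{introloj}
\dist\left( E(u), 4\pi\Z \right) \leq C \| \T(u) \|^\alpha,
\end{equation}
where $\|\cdot\|$ denotes the $L^2$ norm. The obstacle to proving one is that a map with small tension may consist of many bubbles, of both orientations and at unrelated scales.

Topping established (\ref{introloj}) with $\alpha = 2$ for maps of nearly minimal energy in their homotopy class \cite{toppingrigidity}, and later near bubble trees satisfying certain nondegeneracy conditions \cite{toppingannals}. He also showed that $\alpha = 2$ is impossible in general \cite{toppingzero}. Waldron \cite[Theorem 1.1]{waldron} proved (\ref{introloj}) for all maps with $E(u) \leq 4\pi k$ in the following two forms:
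\begin{itemize}
\item[($a$)] with $\alpha = 1$ and $C = C(k);$
\item[($b$)] with any $1 < \alpha < \frac{2L+2}{2L+1},$ for some integer $L = L(k),$ provided that $u$ has energy at least $\kappa > 0$ on an open set $\Gamma$ and small energy on a larger open set $\hat\Gamma \Supset \Gamma.$ In this case $C$ depends also on $\alpha, \kappa, \Gamma,$ and $\hat\Gamma.$
\end{itemize}
His argument is by contradiction. It extracts a bubble tree, bounds the energy density from below on each neck by three-annulus and multi-annulus estimates, and runs several inductions over the tree.

The purpose of this paper is to prove both statements directly, without $\eps$-regularity, compactness, or any decomposition of the map. The proof shows that the additional hypotheses in ($b$) can be dropped.

\subsection{Related work}
Near a fixed harmonic map, (\ref{introloj}) is a case of Simon's theorem \cite{simon}. For general analytic targets, inequalities near bubble trees with a single bubble are due to Rupflin \cite{rupflinsimple, rupflinlow} and Rupflin, Waldron, and Woodward \cite{rww}. For arbitrary bubble trees in $S^2,$ we know of no earlier proof besides that of \cite{waldron}.

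Our ingredients have the following origins. The loop of flat connections attached to a harmonic map goes back to Pohlmeyer \cite{pohlmeyer} and is the basis of Uhlenbeck's theory of extended solutions \cite{uhlenbeck}. Within that theory, Valli \cite{valli} proved that the energy of harmonic spheres in $\mathrm{U}(n)$ is quantized, and the energy has been identified with a second Chern class by Anand \cite{anand} and with the class of the extended solution in $\pi_3(\mathrm{U}(n))$ by Dunajski and Plansangkate \cite{dunajski}. Comparing the Chern-Simons action of an almost-flat connection on $S^1 \times \Sigma$ with that of a flat one is a familiar device in gauge theory; see Wehrheim \cite{wehrheim}. In \S\ref{sec:preloj} we combine these ideas for maps which are not harmonic.

In \S\ref{sec:density}, the estimate on the Hopf differential is Topping's \cite[Lemma 2.5]{toppingannals}, as is the strategy of playing it against a lower bound for one of the two energy densities. That strategy is also central to \cite{waldron}. We carry it out using a regularization of the Bochner formula for $\log|\p u|$ of Schoen and Yau \cite{schoenyau} and the exponential integrability argument of Brezis and Merle \cite{brezismerle}. Everything we need from the works mentioned in this subsection is proved below.

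\subsection{\L ojasiewicz inequalities}
Here is the main result.

\begin{thm}\label{thm:loj}
For each $k \in \N$ there is a constant $C_k$ with the following property. If $u \in W^{2,2}(S^2,S^2)$ and $E(u) \leq 4\pi k,$ then for some $n \in \{0, \ldots, k\}$ and all $1 \leq \alpha \leq 1 + \frac{1}{4k},$
\[
\left| E(u) - 4\pi n \right| \leq C_k \| \T(u) \|^{\alpha}.
\]
\end{thm}

The case $\alpha = 1$ is statement ($a$) above. Statement ($b$) follows with $L = 2k,$ since $\frac{4k+2}{4k+1} < 1 + \frac{1}{4k},$ and so does its variant \cite[Theorem 1.4]{waldron}. The gain in the exponent has the correct order in $k;$ see Remark \ref{rmk:sharp}.

The same method yields the refinement of ($a$) given in \cite[Theorem 1.2]{waldron}. Write $E = E_\p + E_\dbar$ for the splitting into holomorphic and antiholomorphic energy, recalled in \S\ref{sec:prelim}.

\begin{thm}\label{thm:lambdaloj}
There is a universal constant $\eps_0 > 0$ with the following property. Let $0 < \beta < 1$ and $\lambda \geq 0,$ and let $\Omega \subset S^2$ be a measurable set whose complement has area at most $\lambda^2.$ If $u \in W^{2,2}(S^2,S^2)$ satisfies $E(u) \leq 4\pi k$ and $E_\dbar(u,\Omega) < \eps_0,$ then
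\[
\dist\left( E(u), 4\pi\Z \right) \leq C_{k,\beta} \left( \|\T(u)\|^2 + \lambda^{1-\beta} \|\T(u)\| \right).
\]
The same is true with $E_\p$ in place of $E_\dbar.$
\end{thm}

In \cite{waldron}, $\Omega$ is the complement of at most $k$ disks, and further conditions are imposed on annuli around them.

\subsection{Application to harmonic map flow}
Because Theorem \ref{thm:loj} is unconditional, the uniqueness of weak limits proved in \cite[Corollary 1.6]{waldron} extends to the case of a constant limit.

\begin{cor}\label{cor:flow}
Let $u(t) : S^2 \to S^2$ be a Struwe solution of harmonic map flow with $E(u(0)) \leq 4\pi k.$ There are a harmonic map $u_\infty$ and a constant $C,$ depending on the solution, such that
\[
\| u(t) - u_\infty \| \leq C t^{-\frac{1}{4k-1}}
\]
for all large $t.$ Moreover, the measures $|du(t)|^2 \, dV$ converge weakly as $t \to \infty,$ so the points at which energy concentrates do not depend on a choice of sequence of times.
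\end{cor}

\subsection{Idea of proof}
Suppose that $\|\T(u)\|$ is small. Theorem \ref{thm:loj} is a consequence of two global inequalities. The first is
\begin{equation}\label{idea1}
\dist\left( E(u), 4\pi\Z \right) \leq C_p \min\left\{ \|\p u\|_{L^p}, \|\dbar u\|_{L^p} \right\} \|\T(u)\| \qquad (p > 1).
\end{equation}
To prove it, we write down a loop of $\mathrm{SU}(2)$ connections whose curvature is bounded by $|\T(u)|$ and whose action is $2\pi E_\dbar(u).$ Solving a linear equation turns it into a loop of flat connections, and the action of such a loop is $8\pi^2$ times an integer. With $p = 2,$ (\ref{idea1}) already gives the exponent $\alpha = 1.$

The second inequality is
\begin{equation}\label{idea2}
\|\p u\|_{L^q} \|\dbar u\|_{L^q} \leq C_k \|\T(u)\|
\end{equation}
for a certain $q = q(k) \in (0,1).$ The Hopf differential controls the integral of the product $|\p u| |\dbar u|.$ We can separate the two factors because each of them, suitably regularized, is bounded in $L^q$ by its geometric mean, and geometric means are multiplicative. One of the factors in (\ref{idea2}) must be $O(\|\T(u)\|^{1/2}),$ and interpolation with the energy bound then makes the minimum in (\ref{idea1}) polynomially small.

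\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}
Until \S\ref{sec:main}, all maps, sections, and connections are smooth. Integrals are over $S^2$ unless indicated otherwise. We write $\|f\|_p = \left( \int |f|^p \, dV \right)^{1/p}$ for every $0 < p < \infty,$ and recall that H\"older's inequality $\|fg\|_r \leq \|f\|_p \|g\|_q,$ where $\frac1r = \frac1p + \frac1q,$ holds in this whole range. The dependence of constants is indicated by subscripts.

Let $e^1, e^2$ be a local oriented orthonormal coframe, so that $*e^1 = e^2$ and $*e^2 = -e^1.$ The Hodge star acts by $-i$ on $(1,0)$-forms and by $i$ on $(0,1)$-forms. We identify $\R^3$ with $\su(2),$ the imaginary quaternions, so that the matrix product of $v, w \in \R^3$ is
\[
vw = -\LA v,w \RA + v \times w.
\]
In particular $\tr(vw) = -2\LA v,w \RA.$ Complex $2 \times 2$ matrices are given the norm $|M|^2 = \frac12 \tr(MM^*),$ and wedge products of matrix-valued forms are taken using the matrix product.

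\subsection{The 2-sphere}
Given $u : S^2 \to S^2,$ write $du = u_1 e^1 + u_2 e^2$ and $\T = \T(u).$ The holomorphic and antiholomorphic energy densities are
\[
e_\p = \tfrac14 |u_1 - u \times u_2|^2, \qquad e_\dbar = \tfrac14 |u_1 + u \times u_2|^2,
\]
and $E_\p, E_\dbar$ denote their integrals. We have $e_\p + e_\dbar = \frac12|du|^2,$ while $J = e_\p - e_\dbar$ is the Jacobian, i.e., $u_1 \times u_2 = Ju.$ Hence
\begin{equation}\label{degree}
E(u) = 4\pi \deg(u) + 2E_\dbar(u).
\end{equation}
We represent $\p u$ and $\dbar u$ by the $\R^3$-valued 1-forms
\[
\omega_\pm = \tfrac12 \left( du \pm u \times {*du} \right),
\]
which satisfy
\begin{equation}\label{type}
|\omega_+|^2 = 2e_\p, \qquad |\omega_-|^2 = 2e_\dbar, \qquad {*\omega_\pm} = \mp\, u \times \omega_\pm.
\end{equation}
Replacing $u$ by $-u$ interchanges $|\omega_+|$ and $|\omega_-|$ and preserves $|\T|.$

\begin{lemma}\label{lemma:structure}
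We have
\begin{equation}\label{structure}
d\omega_\pm = \pm \tfrac12 (u \times \T) \, dV, \qquad d{*\omega_-} = \omega_- \wedge \omega_- + \tfrac12 \T \, dV.
\end{equation}
\end{lemma}
\begin{proof}
The first identity holds because $d(u \times {*du}) = (u \times \Delta u) \, dV.$ For the second, we differentiate $*\omega_- = \frac12({*du} + u \times du)$ to get
\[
d{*\omega_-} = \tfrac12 \left( \Delta u + 2 u_1 \times u_2 \right) dV = \left( \tfrac12 \T - 2 e_\dbar \, u \right) dV.
\]
On the other hand, $\omega_- = P e^1 - (u \times P) e^2,$ where $P = \frac12(u_1 + u \times u_2)$ is orthogonal to $u$ and $|P|^2 = e_\dbar.$ Thus $\omega_- \wedge \omega_- = -2 P \times (u \times P) \, dV = -2 e_\dbar \, u \, dV.$
\end{proof}

\section{Pre-\L ojasiewicz estimate}\label{sec:preloj}

The goal of this section is (\ref{idea1}). No bound on the energy is required.

\subsection{Almost-flat connections}
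We regard a $2 \times 2$ matrix-valued 1-form $A$ as the connection $d + A$ on $S^2 \times \C^2.$ Its curvature is $F_A = dA + A \wedge A,$ and it acts on matrix-valued 1-forms by $d_A \eta = d\eta + A \wedge \eta + \eta \wedge A.$ A \emph{loop} is a family depending smoothly on $\theta \in S^1 = \R/2\pi\Z,$ and a dot denotes $\p/\p\theta.$

We shall use Grothendieck's theorem \cite{grothendieck} that every holomorphic vector bundle on $S^2 = \C\mathbb{P}^1$ is a direct sum of line bundles $\mathcal{O}(m).$

\begin{lemma}\label{lemma:flatten}
There is a universal constant $0 < \delta_0 \leq 1$ as follows. Let $A_\theta$ be a loop of $\su(2)$-valued 1-forms with $\|F_{A_\theta}\| \leq \delta_0.$ Then there is a loop $b_\theta$ of matrix-valued $(1,0)$-forms such that $A_\theta - b_\theta$ is flat and trace-free, and
\[
\|b_\theta\|_r \leq C_r \|F_{A_\theta}\| \qquad (1 \leq r < \infty).
\]
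\end{lemma}
\begin{proof}
Fix $A = A_\theta,$ and let $\eta$ be any matrix-valued $(1,0)$-form. Since $*\eta = -i\eta,$ we have $|d_A^*\eta| = |d_A\eta|.$ The Weitzenb\"ock formula for 1-forms on the unit sphere therefore gives
\[
\|\nabla_A \eta\|^2 + \|\eta\|^2 \leq 2\|d_A\eta\|^2 + C \|F_A\| \|\eta\|_4^2.
\]
The connection is unitary, so the Kato and Sobolev inequalities give $\|\eta\|_r^2 \leq C_r ( \|\nabla_A\eta\|^2 + \|\eta\|^2 ),$ with $C_r$ independent of $A.$ For $\delta_0$ small we may absorb the curvature term, leaving
\begin{equation}\label{coercive}
\|\eta\|_r \leq C_r \|d_A\eta\|.
\end{equation}

The operator $\dbar + A^{0,1}$ makes $S^2 \times \C^2$ into a holomorphic bundle $\mathcal{E}$ of degree zero, so $\mathcal{E} \cong \mathcal{O}(m) \oplus \mathcal{O}(-m)$ with $m \geq 0.$ The holomorphic sections of $\Lambda^{1,0} \otimes \operatorname{End}\mathcal{E}$ are the solutions of $d_A\eta = 0,$ and these vanish by (\ref{coercive}). As this bundle has $\mathcal{O}(2m-2)$ as a summand, we must have $m = 0.$ Thus $\mathcal{E}$ has a global holomorphic frame. The inverse of the matrix of this frame is a map $g : S^2 \to \mathrm{GL}_2(\C)$ with $\dbar g = gA^{0,1}.$ Since $\tr A = 0,$ the function $\det g$ is holomorphic, hence constant.

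It follows that $B = g^{-1}dg$ is flat and trace-free, and that $b = A - B$ has type $(1,0).$ In particular $b \wedge b = 0,$ so
\[
0 = F_{A-b} = F_A - d_A b.
\]
The estimate on $b$ is now (\ref{coercive}).

Finally, let $D_\theta$ be the restriction of $d_{A_\theta}$ to $(1,0)$-forms. It is elliptic and, by (\ref{coercive}), injective. Hence $D_\theta^* D_\theta : W^{j+2,2} \to W^{j,2}$ is a smooth loop of isomorphisms for every $j,$ and $b_\theta = (D_\theta^* D_\theta)^{-1} D_\theta^* F_{A_\theta}$ is smooth in $\theta \in S^1.$
\end{proof}

\subsection{The action of a loop}
The \emph{Chern-Simons action} of a loop of connections is
\[
\CS(A) = \int_0^{2\pi} \!\! \int_{S^2} \tr \big( A_\theta \wedge \dot A_\theta \big) \, d\theta.
\]
The following fact is standard.

\begin{lemma}\label{lemma:integer}
If $B_\theta$ is a loop of flat, trace-free connections, then $\CS(B) \in 8\pi^2\Z.$
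\end{lemma}
\begin{proof}
Fix $x_0 \in S^2.$ As $S^2$ is simply connected, there is a unique $g_\theta : S^2 \to \mathrm{SL}_2(\C)$ with $dg_\theta = g_\theta B_\theta$ and $g_\theta(x_0) = 1.$ These form a smooth map $g : S^2 \times S^1 \to \mathrm{SL}_2(\C),$ which pulls the Maurer-Cartan form $\Theta$ back to $B + \xi \, d\theta,$ where $\xi = g^{-1}\dot g.$ Thus
\[
g^* \tr(\Theta \wedge \Theta \wedge \Theta) = 3 \tr(B \wedge B \, \xi) \wedge d\theta.
\]
Using $\dot B = d\xi + B\xi - \xi B,$ Stokes's theorem, and $dB = -B \wedge B,$ we also have
\[
\int \tr(B \wedge \dot B) = \int \tr(dB \, \xi) + 2\int \tr(B \wedge B \, \xi) = \int \tr(B \wedge B \, \xi).
\]
So $3\CS(B)$ is a period of the closed form $\tr(\Theta \wedge \Theta \wedge \Theta).$ The group $\mathrm{SL}_2(\C)$ deformation retracts onto $\mathrm{SU}(2),$ the unit 3-sphere, where this form is $\pm 12$ times the volume form. Its periods therefore lie in $24\pi^2\Z.$
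\end{proof}

\begin{thm}[Pre-\L ojasiewicz estimate]\label{thm:preloj}
If $\|\T(u)\| \leq \delta_0$ and $1 < p < \infty,$ then
\[
\dist\left( E(u), 4\pi\Z \right) \leq C_p \min\left\{ \|\omega_+\|_p, \|\omega_-\|_p \right\} \|\T(u)\|.
\]
\end{thm}
\begin{proof}
Since we may replace $u$ by $-u,$ it suffices to prove the bound with $\omega = \omega_-.$ Consider the loop
\[
A_\theta = s \, \omega + t \, {*\omega}, \qquad s = \tfrac12 \sin\theta, \quad t = \tfrac12 (\cos\theta - 1).
\]
Every matrix-valued 1-form on a surface satisfies ${*\omega} \wedge {*\omega} = \omega \wedge \omega$ and ${*\omega} \wedge \omega = -\omega \wedge {*\omega}.$ Hence $A \wedge A = (s^2 + t^2) \, \omega \wedge \omega = -t \, \omega \wedge \omega,$ and (\ref{structure}) gives
\[
F_A = \tfrac12 \left( t \, \T - s \, u \times \T \right) dV.
\]
In particular $\|F_A\| \leq \|\T\|.$ Next, $\tr(\omega \wedge \omega) = 0$ and $\tr(\omega \wedge {*\omega}) = -4e_\dbar \, dV,$ so
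\[
\tr(A \wedge \dot A) = (s\dot t - t\dot s) \tr(\omega \wedge {*\omega}) = (1 - \cos\theta) \, e_\dbar \, dV.
\]
Consequently
\[
\CS(A) = 2\pi E_\dbar(u).
\]

Let $b_\theta$ be given by Lemma \ref{lemma:flatten}. By Lemma \ref{lemma:integer}, $\CS(A - b) = 8\pi^2 j$ for some $j \in \Z.$ We have $b \wedge \dot b = 0,$ since both forms have type $(1,0).$ Expanding $\CS(A - b)$ and integrating by parts in $\theta,$ we obtain
\[
8\pi^2 j = 2\pi E_\dbar(u) - 2 \int_0^{2\pi} \!\! \int_{S^2} \tr(b \wedge \dot A) \, d\theta.
\]
As $|\dot A| \leq |\omega|$ and $\|b\|_{p/(p-1)} \leq C_p \|\T\|,$ H\"older's inequality gives $|E_\dbar(u) - 4\pi j| \leq C_p \|\omega\|_p \|\T\|.$ The result follows from (\ref{degree}).
\end{proof}

\section{Estimates on the energy densities}\label{sec:density}

We now bound the minimum appearing in Theorem \ref{thm:preloj}. Fix $k \in \N$ and define $q$ by
\[
\frac1q = k + \frac14.
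\]

\subsection{Almost-holomorphic sections}
For a section $\psi$ of a complex line bundle with connection, let $\p\psi$ and $\dbar\psi$ be the $(1,0)$ and $(0,1)$ parts of $\nabla\psi = \psi_1 e^1 + \psi_2 e^2.$ For a real function $f,$ let $f^\pm = \max\{\pm f, 0\}.$

\begin{lemma}\label{lemma:log}
Let $\psi$ be a section of a Hermitian line bundle over $S^2$ which carries a unitary connection of curvature $-iK \, dV.$ Suppose that
\[
\int K^+ \, dV \leq 4\pi k + 1, \qquad \|\dbar\psi\| \leq \tfrac12.
\]
Let $\bar w$ be the mean value of $w = \frac12 \log(1 + |\psi|^2).$ Then $\|\psi\|_q \leq C_k e^{\bar w}.$
\end{lemma}
\begin{proof}
Write $N = 1 + |\psi|^2,$ and let $\LA \cdot,\cdot \RA$ be the real inner product. Since $*\nabla\psi = -i\nabla\psi + 2i\dbar\psi,$ we have
\[
{*dw} = \frac{\LA \psi, *\nabla\psi \RA}{N} = \gamma + X, \qquad \text{where} \quad \gamma = \frac{\LA i\psi, \nabla\psi \RA}{N}, \quad X = \frac{2\LA \psi, i\dbar\psi \RA}{N}.
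\]
Note that $|X| \leq |\dbar\psi|.$ To compute $d\gamma,$ put $Q = 2\LA i\psi_1, \psi_2 \RA = |\p\psi|^2 - |\dbar\psi|^2.$ Then
\[
d\LA i\psi, \nabla\psi \RA = \left( Q - K|\psi|^2 \right) dV, \qquad dN \wedge \LA i\psi, \nabla\psi \RA = |\psi|^2 Q \, dV,
\]
where the second identity is seen by expanding $\psi_1$ and $\psi_2$ in the basis $\psi, i\psi$ at points where $\psi \neq 0.$ Hence $d\gamma = f \, dV$ with
\[
f = \frac{Q}{N^2} - \frac{K|\psi|^2}{N} \geq -|\dbar\psi|^2 - K^+.
\]
In particular,
\begin{equation}\label{mass}
\int f^- \, dV \leq 4\pi k + \tfrac54 \leq 2\pi m, \qquad \text{where } m = 2k + \tfrac14.
\end{equation}
We have $\Delta w = f + {*dX},$ and both terms have integral zero. So we may write $w = \bar w + w_1 + w_2,$ where $w_1$ and $w_2$ have mean zero, $\Delta w_1 = f,$ and $\Delta w_2 = {*dX}.$

Integration by parts gives $\|dw_2\| \leq \|X\| \leq \frac12.$ The Moser-Trudinger inequality \cite{moser} states that $\int e^h \, dV \leq C\exp\left( \|dh\|^2/16\pi \right)$ for functions $h$ of mean zero on $S^2.$ Thus $\|e^{w_2}\|_r \leq C_r$ for all $0 < r < \infty.$

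For $w_1$ we use the Green's function $\frac{1}{2\pi} \log\frac{2}{|x-y|} \geq 0,$ where $|x-y|$ is the distance in $\R^3.$ By (\ref{mass}), there is a probability measure $\nu$ with $f^- \, dV \leq 2\pi m \, \nu,$ and so
\[
w_1(x) = -\frac{1}{2\pi} \int \log\frac{2}{|x-y|} \, f(y) \, dV_y \leq m \int \log\frac{2}{|x-y|} \, d\nu(y).
\]
Jensen's inequality now gives
\[
\int e^{rw_1} \, dV \leq \iint \left( \frac{2}{|x-y|} \right)^{rm} dV_x \, d\nu(y) \leq C_{r,k}
\]
whenever $0 < rm < 2.$ Since $qm < 2,$ this holds for some $r > q.$ By H\"older's inequality, $\|\psi\|_q \leq \|e^w\|_q = e^{\bar w} \|e^{w_1} e^{w_2}\|_q \leq C_k e^{\bar w}.$
\end{proof}

\subsection{Repulsion}
We need only the $L^1$ case of Topping's estimate on the Hopf differential.

\begin{lemma}\label{lemma:hopf}
Every $u : S^2 \to S^2$ satisfies $\int |\omega_+| |\omega_-| \, dV \leq 4 \|du\| \|\T(u)\|.$
\end{lemma}
\begin{proof}
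In a stereographic coordinate $z = x + iy,$ the metric is $\sigma^2|dz|^2$ with $\sigma = 2/(1 + |z|^2).$ Let
\[
\phi = u_z \cdot u_z = \tfrac14 \left( |u_x|^2 - |u_y|^2 - 2i\LA u_x, u_y \RA \right),
\]
where the dot product is complex-bilinear. From $4 e_\p e_\dbar = \frac14|du|^4 - J^2$ we get $|\omega_+| |\omega_-| \, dV = 2|\phi| \, dx \, dy.$ Also $\phi_{\bar z} = \frac12 \sigma^2 \, \T \cdot u_z$ and $|u_z| = \frac12 \sigma |du| \leq |du|,$ so $\int_\C |\phi_{\bar z}| \, dx \, dy \leq \frac12 \|du\| \|\T\|.$ Since $\phi$ tends to zero at infinity, the Cauchy-Pompeiu formula expresses it as the convolution of $\phi_{\bar z}$ with $1/(\pi z).$ This kernel has $L^1$ norm at most $2$ on any unit disk, so
\[
\int_{|z| \leq 1} |\phi| \, dx \, dy \leq \|du\| \|\T\|.
\]
Adding the corresponding estimate for the opposite hemisphere completes the proof.
\end{proof}

\begin{prop}\label{prop:repulsion}
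If $E(u) \leq 4\pi k + 1$ and $0 < \|\T(u)\| \leq 1,$ then
\[
\|\omega_+\|_q \|\omega_-\|_q \leq C_k \|\T(u)\|.
\]
\end{prop}
\begin{proof}
Put $\delta = \|\T\|.$ Let $L_\pm$ be the bundle $u^*TS^2,$ with its pullback connection and with $i$ acting by $v \mapsto \pm u \times v.$ By (\ref{type}), $*\omega_\pm = -i\omega_\pm,$ so $\omega_\pm$ is a section of the line bundle $\Lambda^{1,0} \otimes L_\pm.$ This bundle has curvature $-iK_\pm \, dV,$ where
\[
K_\pm = -1 \pm J \leq \tfrac12 |du|^2.
\]
For a bundle-valued $(1,0)$-form, the $(0,1)$ part of the covariant derivative has the same norm as the exterior covariant derivative, because $|d\bar z \otimes dz| = |d\bar z \wedge dz|.$ In our case the exterior covariant derivative is the component of $d\omega_\pm$ orthogonal to $u.$ So (\ref{structure}) gives $|\dbar\omega_\pm| = \frac12|\T|.$

Lemma \ref{lemma:log} therefore applies to $\psi_\pm = \omega_\pm/\delta.$ Let $w_\pm$ be the corresponding functions, and note that $\delta e^{w_\pm} \leq \delta + |\omega_\pm|.$ By Jensen's inequality,
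\begin{align*}
\|\omega_+\|_q \|\omega_-\|_q \leq C_k \delta^2 e^{\bar w_+ + \bar w_-} & \leq C_k \delta^2 \int e^{w_+ + w_-} \, dV \\
& \leq C_k \int \left( \delta + |\omega_+| \right) \left( \delta + |\omega_-| \right) dV.
\end{align*}
The last integral is at most $C_k\delta,$ by Lemma \ref{lemma:hopf} and the energy bound.
\end{proof}

\subsection{Concentrated antiholomorphic energy}
The next estimate is used only for Theorem \ref{thm:lambdaloj}. It rests on the classical observation that when $u$ is harmonic, a primitive of $\omega_-$ solves the constant-mean-curvature equation (see \cite{helein}).

\begin{prop}\label{prop:concentrated}
There is a universal $\eps_0 > 0$ as follows. Suppose that $E(u) \leq 4\pi k + 1,$ $\|\T(u)\| \leq 1,$ and $E_\dbar(u,\Omega) < \eps_0,$ where $S^2 \setminus \Omega$ has area at most $\lambda^2.$ Let $0 < \beta < 1$ and $\frac1p = 1 - \frac{\beta}{8}.$ Then
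\[
\|\omega_-\|_p \leq C_{k,\beta} \left( \|\T(u)\| + \lambda^{1-\beta} \right).
\]
\end{prop}
\begin{proof}
Write $\omega = \omega_-,$ $\delta = \|\T\|,$ and $\mu = 1 - \frac{\beta}{2}.$ In view of the energy bound, we may assume $\lambda \leq 1.$ Take the Hodge decomposition $\omega = dv + \rho,$ where $v$ has mean zero and $d{*\rho} = 0.$ Then $\|\rho\| \leq C\|d\omega\| \leq C\delta,$ and $\|v\|_r \leq C_{r,k}$ for all $r < \infty.$ By (\ref{structure}),
\[
d{*dv} = d(v\omega) + h, \qquad h = \rho \wedge \omega - v \, d\omega + \tfrac12 \T \, dV,
\]
and $\|h\|_1 \leq C_k\delta.$ For $1 < r < 2$ we have $L^1 \subset W^{-1,r},$ so the $W^{1,r}$ estimate for the Laplacian gives
\begin{equation}\label{elliptic}
\|dv\|_r \leq C_r \|v\omega\|_r + C_{r,k} \, \delta.
\end{equation}
Take $r = \frac43,$ and split $v\omega$ into its parts on $\Omega$ and on $S^2 \setminus \Omega.$ By the Sobolev and H\"older inequalities,
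\[
\|v\|_4 + \|dv\|_{4/3} \leq C\sqrt{\eps_0} \, \|v\|_4 + C_k \left( \|v\|_{L^4(S^2 \setminus \Omega)} + \delta \right),
\]
where $C$ is universal. Fix $\eps_0$ so that the first term on the right can be absorbed. Since $\|v\|_{L^4(S^2 \setminus \Omega)} \leq \lambda^{\mu/2} \|v\|_{8/\beta},$ we obtain $\|v\|_4 + \|\omega\|_{4/3} \leq C_{k,\beta} ( \delta + \lambda^{\mu/2} ).$ Hence
\[
\|v\omega\|_1 \leq C_{k,\beta} \left( \delta^2 + \lambda^\mu \right), \qquad \|v\omega\|_{4/3} \leq \|v\|_4 \|\omega\| \leq C_k.
\]
As $\frac1p = \mu + \frac34(1 - \mu),$ interpolation gives
\[
\|v\omega\|_p \leq C_{k,\beta} \big( \delta^{2\mu} + \lambda^{\mu^2} \big) \leq C_{k,\beta} \big( \delta + \lambda^{1-\beta} \big).
\]
The result follows from (\ref{elliptic}) with $r = p$ and the bound on $\rho.$
\end{proof}

\section{Main theorems}\label{sec:main}

\subsection{Proof of Theorems \ref{thm:loj}-\ref{thm:lambdaloj}}
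We begin with two reductions. Since $W^{2,2} \subset C^0 \cap W^{1,4},$ mollifying $u$ and projecting to $S^2$ produces smooth maps which converge to $u$ in $W^{2,2}.$ Their tension fields converge in $L^2,$ and their densities $e_\p$ and $e_\dbar$ converge in $L^1.$ It is therefore enough to estimate $\dist(E(u), 4\pi\Z)$ for smooth $u$ with $E(u) \leq 4\pi k + 1.$ Next, let $\delta = \|\T(u)\|.$ The distance in question never exceeds $2\pi,$ and by Theorem \ref{thm:preloj} it vanishes if $\delta = 0.$ So we may assume $0 < \delta \leq \delta_0 \leq 1.$

By Proposition \ref{prop:repulsion}, one of the two forms $\omega = \omega_\pm$ satisfies $\|\omega\|_q \leq C_k \delta^{1/2}.$ Define $p > 1$ by
\[
\frac1p = \frac{1}{2k} \cdot \frac1q + \left( 1 - \frac{1}{2k} \right) \cdot \frac12 = 1 - \frac{1}{8k}.
\]
By H\"older's inequality,
\[
\|\omega\|_p \leq \|\omega\|_q^{\frac{1}{2k}} \|\omega\|^{1 - \frac{1}{2k}} \leq C_k \delta^{\frac{1}{4k}}.
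\]
Theorem \ref{thm:preloj} now gives $\dist(E(u), 4\pi\Z) \leq C_k \delta^{1 + \frac{1}{4k}} \leq C_k \delta^\alpha.$ A multiple of $4\pi$ nearest to a point of $[0, 4\pi k]$ lies in that interval, so Theorem \ref{thm:loj} is proved.

Theorem \ref{thm:lambdaloj} follows by inserting Proposition \ref{prop:concentrated} into Theorem \ref{thm:preloj}. For the statement about $E_\p,$ replace $u$ by $-u.$ \qed

\begin{rmk}\label{rmk:sharp}
For odd $k = 2m + 1 \geq 3,$ Theorem \ref{thm:loj} fails with any exponent larger than $1 + \frac{1}{k-2}.$ Indeed, for small $\lambda > 0,$ let $u$ be the smooth map given in stereographic coordinates by
\[
\zeta = \lambda^m \left( z^{-m} - \bar z^m \right).
\]
The two hemispheres are exchanged by the symmetry $\zeta(1/\bar z) = -\zeta(z).$ On $D = \{|z| \leq 1\},$ the map is constant along the boundary and has degree $m,$ so
\[
E(u) - 8\pi m = 4E_\dbar(u,D) = \int_D \frac{16 |\zeta_{\bar z}|^2}{(1 + |\zeta|^2)^2} \, dx \, dy = (16\pi m + o(1)) \lambda^{2m}
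\]
as $\lambda \to 0.$ Since $\zeta_{z\bar z} = 0,$ on $D$ we have
\[
|\T(u)| \leq \frac{C |\zeta| |\zeta_z| |\zeta_{\bar z}|}{(1 + |\zeta|^2)^2} \leq C_m \frac{\lambda^{2m}}{|z|^2} \min\left\{ \frac{|z|^{3m}}{\lambda^{3m}}, 1 \right\},
\]
whence $\|\T(u)\| \leq C_m \lambda^{2m-1}.$ This forces $\alpha \leq \frac{2m}{2m-1}.$
\end{rmk}

\subsection{Proof of Corollary \ref{cor:flow}}
This is the usual argument of \L ojasiewicz and Simon \cite{simon}. By \cite{struwe}, the solution has nonincreasing energy, is a smooth solution of $\p_t u = \T(u)$ for large $t,$ and converges weakly in $W^{1,2}$ to a harmonic map $u_\infty$ along some sequence of times tending to infinity. Put
\[
\delta(t) = \|\T(u(t))\|, \qquad E_\infty = \lim_{t \to \infty} E(u(t)), \qquad H(t) = E(u(t)) - E_\infty.
\]
For large $t$ we have $H' = -\delta^2,$ so $\liminf_{t \to \infty} \delta(t) = 0.$ Theorem \ref{thm:loj} shows first that $E_\infty \in 4\pi\Z,$ and then that $H \leq C_k\delta^\alpha$ for large $t,$ where $\alpha = 1 + \frac{1}{4k}.$ If $H$ reaches zero, the solution is eventually stationary and there is nothing to prove. Otherwise, for some $c > 0$ and all large $t,$
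\[
\big( H^{1 - \frac{2}{\alpha}} \big)' \geq c, \qquad -\big( H^{1 - \frac{1}{\alpha}} \big)' \geq c\,\delta.
\]
Integrating both inequalities, we find
\[
\int_t^\infty \|\p_s u(s)\| \, ds \leq C H(t)^{\frac{\alpha-1}{\alpha}} \leq C t^{-\frac{\alpha-1}{2-\alpha}} = C t^{-\frac{1}{4k-1}},
\]
which gives the convergence in $L^2.$ Finally, for $\varphi \in C^1(S^2),$
\[
\left| \frac{d}{dt} \int \tfrac12 |du|^2 \varphi \, dV \right| \leq \delta^2 \sup|\varphi| + \delta \, \|du\| \sup|d\varphi|.
\]
The right-hand side is integrable near $t = \infty.$ Since the energy measures have bounded mass, they converge weakly. \qed

\end{document}
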